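# A solution of Brockett's stabilization problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1999 Brockett asked when the system $\dot x=Ax+Bu$, $y=Cx$ can be stabilized by memoryless time-varying feedback $u=K(t)y$. We give necessary and sufficient conditions in all dimensions by computing the best achievable growth exponent. For a minimal system of order $n$, this exponent is $\operatorname{tr}A/n$ if $CB=0$. It is $-\infty$ if $CB\ne0$ and there are two independent inputs or outputs. In the remaining case it is either $-\infty$ or the mean real part of the $j$ rightmost zeros, where $j$ is determined by a positivity condition on the impulse response. That case is NP-hard and admits no semialgebraic criterion. We also solve the decentralized version of the problem and the version with a feedback delay.

## 1. Introduction

### 1.1 The problems and previous work

Brockett [1] asked when there are time-dependent gains for which

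$$\dot x=(A+BK(t)C)x \tag{1}$$

is asymptotically stable. He asked the same question for the decentralized system

$$\dot x=\Big(A+\sum_i B_iK_i(t)C_i\Big)x. \tag{2}$$

Insperger and Stépán [2] posed it for a given delay $\tau>0$:

$$\dot x(t)=Ax(t)+BK(t)Cx(t-\tau). \tag{3}$$

For (1), Leonov [3] and Moreau and Aeyels [4] found sufficient conditions, which are also necessary for classes of single-input single-output systems of orders two and three. Further conditions appear in [5, 6]. Sun [7] gave a sufficient condition for (2) in the minimum-phase case, and lists both general problems as open. When all entries of a nonderogatory matrix $A$ may oscillate with zero mean, the criterion is $\operatorname{tr}A<0$ (Meerkov [8]).

Zhang and Fridman [9] recently stabilized every minimal (controllable and observable) system in prescribed time. Their controllers use either up to $n$ delayed outputs, or the current output together with a delayed one. This leaves (1), (2) and (3) open.

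### 1.2 Results

Gains are locally integrable, with no bound on their size. Let $\Phi_K(t)$ be the transition matrix of (1) or (2), and put

$$\beta=\inf_K\ \limsup_{t\to\infty}\frac1t\log\|\Phi_K(t)\|.$$

By Lemma 2.1 below, a stabilizing gain exists if and only if $\beta<0$, and it can then be chosen smooth, periodic and exponentially stabilizing. For (1), $\beta$ is the maximum of its value for the minimal part and the real parts of the uncontrollable or unobservable eigenvalues. It therefore suffices to treat minimal systems.

Call a minimal system *exceptional* if $\operatorname{rank}B=\operatorname{rank}C=1$ and $CB\neq0$. In a suitable basis it has the form

$$A=\begin{pmatrix}a&p\\ q&Z\end{pmatrix},\qquad BK(t)C=k(t)\,e_1e_1^\top,$$

with $a$ and $k$ scalar. The eigenvalues $\zeta_1,\dots,\zeta_{n-1}$ of $Z$ are the zeros of the transfer function $G(s)=e_1^\top(sI-A)^{-1}e_1$. Order them, and the eigenvalues $\lambda_1,\dots,\lambda_n$ of $A$, by decreasing real part.

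If $\operatorname{Re}\lambda_j>\operatorname{Re}\lambda_{j+1}$, let $\Pi_j$ be the spectral projection of $A$ for $\lambda_1,\dots,\lambda_j$, and set

$$\Gamma_j(t)=e^{tA}\Pi_j\quad(t\le0),\qquad \Gamma_j(t)=-e^{tA}(I-\Pi_j)\quad(t>0).$$

The entry $\Gamma_j(t)_{11}$ can be read from the partial fraction expansion of $G$.

**Condition $(D_j)$.** We have $\operatorname{Re}\lambda_j>\operatorname{Re}\lambda_{j+1}$, and for all $N\ge1$, all $t_1<\dots<t_N$ and all $\varepsilon\in\{0,1\}^N$,

$$(-1)^{\varepsilon_1+\dots+\varepsilon_N}\det\big[\Gamma_j(t_l-t_m)_{11}-\varepsilon_l\delta_{lm}\big]_{l,m=1}^N\ \ge0. \tag{4}$$

**Theorem 1 (Brockett's problem).** Let $(A,B,C)$ be minimal of order $n$.

- **(a)** If $CB=0$, then $\beta=\operatorname{tr}A/n$. The system is stabilizable if and only if $\operatorname{tr}A<0$.
- **(b)** If $CB\ne0$ and $\max(\operatorname{rank}B,\operatorname{rank}C)\ge2$, then $\beta=-\infty$.
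- **(c)** If the system is exceptional, let $j$ be the least index in $\{1,\dots,n-1\}$ satisfying $(D_j)$. Then
$$\beta=\frac1j\operatorname{Re}(\zeta_1+\dots+\zeta_j).$$
If there is no such index, then $\beta=-\infty$.

For an exceptional system put $h(t)=pe^{tZ}q$. Its Laplace transform is $s-a-1/G(s)$.

**Theorem 2 (explicit tests).** For an exceptional system with $n\ge2$:

- **(i)** $(D_1)$ holds if and only if $h\ge0$ on $[0,\infty)$. Likewise, $(D_{n-1})$ holds if and only if $h\ge0$ on $(-\infty,0]$.
- **(ii)** If $(D_j)$ holds, then $h(0)\ge0$ and $\operatorname{Re}\zeta_j$ is a zero of $G$. Thus $\beta=-\infty$ if $h(0)<0$ or if $G$ has no real zero.
- **(iii)** If all zeros are simple and on the imaginary axis, then $\beta=0$ when $h\ge0$ on $[0,\infty)$, and $\beta=-\infty$ otherwise.

Part (i) makes the answer elementary for $n\le3$. For example, $h(t)=2e^{-\alpha t}-e^t$ with $\alpha>-1$ gives $\beta=(1-\alpha)/2$.

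For $2\le j\le n-2$, condition $(D_j)$ is an infinite family of inequalities, and we do not give an algorithm that decides it. The next theorem shows that no finite algebraic test can cover the exceptional case.

**Theorem 3.** The set of single-input single-output triples of order six for which (1) is stabilizable is not semialgebraic. Deciding stabilizability of exceptional systems with rational entries is NP-hard.

In (2), the feedback term ranges over a linear space $\mathcal V$ spanned by matrices of rank one. Call $(A,\mathcal V)$ *irreducible* if $A$ and $\mathcal V$ have no common invariant subspace other than $0$ and $\mathbb R^n$. Call $\mathcal V$ *diagonal* if, in some basis, it is spanned by $E_a=e_ae_a^\top$, $1\le a\le r$, for some $r\ge1$.

In the diagonal case, let $Z$ be the lower right block of $A$ of size $n-r$, with ordered eigenvalues $\zeta_i$. Define $(D_j)$ as above, using the entries $\Gamma_j(t_l-t_m)_{a_la_m}$ in (4) for all choices of $a_1,\dots,a_N\in\{1,\dots,r\}$.

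**Theorem 4 (decentralized problem).** Put $(A,\mathcal V)$ in block triangular form with irreducible diagonal blocks. Then $\beta$ is the maximum of its values on these blocks. For an irreducible pair:

- **(a)** If every matrix in $\mathcal V$ has trace zero, then $\beta=\operatorname{tr}A/n$.
- **(b)** If some matrix in $\mathcal V$ has nonzero trace and $\mathcal V$ is not diagonal, then $\beta=-\infty$.
- **(c)** If $\mathcal V$ is diagonal, the conclusion of Theorem 1(c) holds with $j$ ranging over $\{1,\dots,n-r\}$.

**Theorem 5 (delayed problem).** For every $\tau>0$, system (3) admits a stabilizing gain if and only if $(A,B)$ is stabilizable and $(A,C)$ is detectable.

If $(A,B,C)$ is minimal, then for every $T>2\tau$ and every $M\in\mathbb R^{n\times n}$ there is a smooth $T$-periodic gain such that all solutions satisfy $x((l+1)T)=Mx(lT)$ for $l\ge0$. For $M=0$, all solutions vanish for $t\ge T$. The threshold $2\tau$ is sharp.

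Theorem 5 gives the prescribed-time stabilization of [9] with a single delayed output and no other measurement.

**Ideas used.** The products $g^Nfg^N$ in Section 3 follow Bochi and Morris [10], who prove an analogue of Proposition 3.1 for perturbations of a compact set of matrices. Here connectedness takes the place of perturbation. Invariant cones in exterior powers appear as obstructions to controllability in [11], building on work of San Martin. The reduction in Theorem 3 is in the spirit of [12]. Section 7 uses the act-and-wait principle of [2, 9].

## 2. Reductions

We study $\dot x=(A+V(t))x$ with $V(t)\in\mathcal V$, where $\mathcal V$ is spanned by rank-one matrices. Let $S_T$ be the set of transition matrices at time $T$, and let $S=\bigcup_{T\ge0}S_T$. Then $S_TS_{T'}\subset S_{T+T'}$, and each element of $S$ is joined to $I$ by a path in $S$.

The closure $\bar S$ in $\mathbb R^{n\times n}$ is a semigroup. It contains $e^V=\lim_{\delta\downarrow0}e^{\delta A+V}$ for every $V\in\mathcal V$, and hence all products

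$$e^{t_NA}e^{V_N}\cdots e^{t_1A}e^{V_1},\qquad t_l>0,\ V_l\in\mathcal V. \tag{5}$$

Transition matrices depend continuously on the gain in $L^1$. By piecewise constant approximation and the Lie product formula, the products (5) are dense in $\bar S$.

Write $\rho$ for the spectral radius.

**Lemma 2.1.**

1. $\beta=\inf\{T^{-1}\log\rho(g):T>0,\ g\in S_T\}$.
2. A stabilizing gain exists if and only if $\beta<0$. It can then be chosen smooth, periodic and exponentially stabilizing.
3. If $A$ and $\mathcal V$ are block triangular, then $\beta$ is the maximum of its values on the diagonal blocks.

*Proof.* The inequality $\ge$ in part 1 follows from $\|g\|\ge\rho(g)$. Conversely, periodic repetition of a gain that produces $g\in S_T$ has exponent $T^{-1}\log\rho(g)$.

Asymptotic stability gives $\|\Phi(T)\|<1$ for some $T$, so $\beta<0$. If $\rho(g)<1$, approximate the corresponding gain by a smooth gain supported in $(0,T)$ and repeat it periodically. This proves part 2.

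A block triangular matrix of rank one has at most one nonzero diagonal block. So the diagonal blocks of $V(t)$ can be chosen independently, and each ranges over a space spanned by rank-one matrices. If $\sigma$ exceeds every block value of $\beta$, choose for each block a gain with exponent below $\sigma$. Then $\rho(\Phi(T))<e^{\sigma T}$ for large $T$, so $\beta<\sigma$. The reverse inequality is immediate from part 1. ∎

Applied to the Kalman decomposition, part 3 gives the reduction to minimal systems stated in the introduction.

**Theorem 4 implies Theorem 1.** For a minimal triple, $\mathcal V=\{BKC\}$ gives an irreducible pair. Indeed, a nonzero invariant subspace is not contained in $\ker C$, by observability. It therefore contains $\operatorname{Im}B$, and equals $\mathbb R^n$ by controllability.

All traces $\operatorname{tr}(BKC)$ vanish exactly when $CB=0$. If $B$ or $C$ has rank at least two, there are a nonzero $b\in\operatorname{Im}B$ and a nonzero $c$ in the row space of $C$ with $cb=0$. Then $bc\in\mathcal V$ is nonzero and nilpotent, so $\mathcal V$ is not diagonal. Exceptional systems are diagonal with $r=1$.

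Sections 3–5 prove Theorem 4.

## 3. Equalizing the leading exponents

Let $\Lambda^jg$ denote the $j$th exterior power of $g$. Order the eigenvalues $\mu_i$ of an invertible matrix $g$ by decreasing modulus, and put

$$L_j(g)=\log\rho(\Lambda^jg)=\sum_{i\le j}\log|\mu_i|,\qquad \beta_j=\inf_{T>0,\ g\in S_T}\frac{L_j(g)}T.$$

We set $L_0=0$. By Lemma 2.1, $\beta_1=\beta$.

For a real projection $\Pi$ of rank $j$, define

$$\Delta_\Pi(g)=\det\big(I+(g-I)\Pi\big).$$

In a basis where $\Pi=\operatorname{diag}(I_j,0)$, this is the leading $j\times j$ minor of $g$. The operator $\Lambda^j\Pi$ is a rank-one projection $v\xi$, with $v$ a vector and $\xi$ a covector, and $\Delta_\Pi(g)=\xi(\Lambda^jg)v$.

Call the index $j$ **positive** if $\Delta_\Pi>0$ on $S$ for some projection $\Pi$ of rank $j$. The index $n$ is always positive.

**Proposition 3.1.** If $j\ge1$ is the least positive index, then $\beta=\beta_j/j$.

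*Proof.* Since $L_1\ge L_j/j$, we have $\beta\ge\beta_j/j$.

Let $\Omega$ be the set of $x\in\mathbb R^j$ for which some $T>0$ and $g\in S_T$ satisfy $L_l(g)<Tx_l$ for $l=1,\dots,j$. Put $x_0=0$.

*Claim. For $1\le i<j$, replacing $x_i$ by $(x_{i-1}+x_{i+1})/2$ maps $\Omega$ into itself.*

Let $g\in S_T$ witness $x\in\Omega$. If $|\mu_i|=|\mu_{i+1}|$, then $2L_i(g)=L_{i-1}(g)+L_{i+1}(g)$, and $g$ also witnesses the new point.

Otherwise let $\Pi$ be the spectral projection of $g$ for $\mu_1,\dots,\mu_i$, which is real. Since $i$ is not positive, $\Delta_\Pi\le0$ somewhere on $S$. As $\Delta_\Pi(I)=1$ and $S$ is path connected, there is $f\in S_{T'}$ with $\Delta_\Pi(f)=0$.

Put $Q=\Lambda^i\Pi$ and $R=(\Lambda^ig)(I-Q)$. Then

$$\Lambda^ig^N=(\mu_1\cdots\mu_i)^NQ+R^N,\qquad \rho(R)=|\mu_1\cdots\mu_{i-1}\mu_{i+1}|,\qquad Q(\Lambda^if)Q=0.$$

The leading term of $\Lambda^i(g^Nfg^N)$ therefore vanishes. By Gelfand's formula,

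$$\limsup_{N\to\infty}\frac{L_i(g^Nfg^N)}N\le L_i(g)+\log\rho(R)=L_{i-1}(g)+L_{i+1}(g).$$

For every other $l$, submultiplicativity gives $\limsup N^{-1}L_l(g^Nfg^N)\le2L_l(g)$. Since $g^Nfg^N\in S_{2NT+T'}$, this matrix witnesses the new point for large $N$. The claim follows.

The averaging maps also preserve $\bar\Omega$. Fix $\sigma>\beta_j$ and minimize $\sum_{i=1}^j(x_i-x_{i-1})^2$ over the nonempty closed set $\{x\in\bar\Omega:x_j=\sigma\}$. An averaging step that changes $x$ strictly decreases this sum. Hence the minimizer is $x_i=i\sigma/j$. Since $\beta\le x_1$ on $\bar\Omega$, we obtain $\beta\le\sigma/j$. ∎

## 4. The non-diagonal case

**Lemma 4.1.** For columns $b_l$, rows $c_l$ and $D=\operatorname{diag}(s_1,\dots,s_N)$,

$$\Delta_\Pi\big((I+s_Nb_Nc_N)\cdots(I+s_1b_1c_1)\big)=\det(I+D\Gamma),$$

where $\Gamma_{lm}=c_l\Pi b_m$ for $l\le m$, and $\Gamma_{lm}=-c_l(I-\Pi)b_m$ for $l>m$.

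*Proof.* Let $\mathbf B$ have columns $b_l$, let $\mathbf C$ have rows $c_l$, and let $L$ be the strictly lower triangular part of $\mathbf{CB}$. When the product $g$ is applied to $x$, its $l$th factor adds $b_lu_l$, where $u=D(\mathbf Cx+Lu)$. Thus $g-I=\mathbf B(I-DL)^{-1}D\mathbf C$. Since $\det(I+XY)=\det(I+YX)$ and $\det(I-DL)=1$,

$$\Delta_\Pi(g)=\det(I-DL+D\mathbf C\Pi\mathbf B)=\det(I+D\Gamma).\qquad∎$$

**Lemma 4.2.** If $\mathcal V\ne0$ is not diagonal, then $\bar S$ contains a line $I+\mathbb RX$ with $X$ of rank one.

*Proof.* If a rank-one $X\in\mathcal V$ has trace zero, then $I+sX=e^{sX}\in\bar S$.

Otherwise $\mathcal V$ is spanned by rank-one projections. Distinct commuting rank-one projections have product zero. As $\mathcal V$ is not diagonal, it contains two such projections $E,F$ that do not commute.

The closed subgroup of $GL_n(\mathbb R)$ generated by $e^{\mathcal V}$ lies in $\bar S$. Its Lie algebra contains

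$$[E,F]=X_1-X_2,\qquad [E,[E,F]]=X_1+X_2,$$

where $X_1=EF(I-E)$ and $X_2=(I-E)FE$. So it contains $X_1$ and $X_2$. Both have square zero and rank at most one, and one of them is nonzero. ∎

**Lemma 4.3.** If $(A,\mathcal V)$ is irreducible and $I+\mathbb RX\subset\bar S$ for some $X=bc$ of rank one, then no index $1\le j<n$ is positive.

*Proof.* Suppose $\Delta_\Pi\ge0$ on $\bar S$, with $\Pi\ne0,I$. For $g_1,g_2,g_3\in\bar S$, the function

$$(s_1,s_2)\mapsto\Delta_\Pi\big(g_3(I+s_2X)g_2(I+s_1X)g_1\big)$$

is nonnegative on $\mathbb R^2$. It is affine in each variable because $X$ has rank one. Hence it is constant.

Let $\mathcal G$ be the group of all products (5) with arbitrary real $t_l$. These products are analytic in their parameters, so the function is also constant for all $g_1,g_2,g_3\in\mathcal G$.

For $f_1,f_2\in\mathcal G$, take $g_1=f_1^{-1}$, $g_2=f_2^{-1}f_1$ and $g_3=f_2$. Lemma 4.1, with $b_l=f_lb$ and $c_l=cf_l^{-1}$, gives

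$$(1+s_1\Gamma_{11})(1+s_2\Gamma_{22})-s_1s_2\Gamma_{12}\Gamma_{21}\equiv1.$$

Hence $\Gamma_{12}\Gamma_{21}=0$, that is,

$$\big(cf_1^{-1}\Pi f_2b\big)\,\big(cf_2^{-1}(I-\Pi)f_1b\big)=0\qquad\text{for all }f_1,f_2\in\mathcal G.$$

By irreducibility, the vectors $fb$ span $\mathbb R^n$ and the covectors $cf^{-1}$ span its dual. So neither factor vanishes identically. Parametrize $f_1$ and $f_2$ by products (5) of a sufficiently large fixed length. The two factors are then nonzero analytic functions on a Euclidean space whose product is zero. This is impossible. ∎

**Proof of Theorem 4(a), (b).** If $\mathcal V=0$, irreducibility forces all eigenvalues of $A$ to have the same real part, and (a) follows.

Otherwise $\mathcal V$ is nonzero and not diagonal in both cases. By Lemmas 4.2 and 4.3 and Proposition 3.1, $\beta=\beta_n/n$. Liouville's formula gives

$$L_n(\Phi(T))=T\operatorname{tr}A+\int_0^T\operatorname{tr}V(t)\,dt.$$

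Thus $\beta_n=\operatorname{tr}A$ in case (a), and $\beta_n=-\infty$ in case (b). ∎

## 5. The diagonal case

Assume that $(A,\mathcal V)$ is irreducible and $\mathcal V=\operatorname{span}(E_1,\dots,E_r)$. Put $E_a(t)=e^{-tA}E_ae^{tA}$.

**Lemma 5.1.** Each of the families $\{A,E_1,\dots,E_r\}$ and $\{E_a(t):a\le r,\ t\in\mathbb R\}$ generates $\mathfrak{gl}_n(\mathbb R)$ as a Lie algebra.

*Proof.* Let $\mathfrak g$ be generated by the first family. For $M\in\mathfrak g$, the brackets $[E_1,M]$ and $[E_1,[E_1,M]]$ show that $(I-E_1)ME_1\in\mathfrak g$. Hence $ME_1\in\mathfrak g$.

Let $U=\{u:ue_1^\top\in\mathfrak g\}$, which contains $e_1$. For $u\in U$ and $M\in\mathfrak g$,

$$[M,ue_1^\top]E_1=(Mu-M_{11}u)e_1^\top\in\mathfrak g.$$

So $U$ is invariant, and $U=\mathbb R^n$. By transposition, $\mathfrak g$ also contains every $e_1u^\top$. The matrices $ue_1^\top$ and $e_1u^\top$ generate $\mathfrak{gl}_n$.

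The Lie algebra generated by the second family is normalized by $A$ and by each $E_a$. It is therefore an ideal of $\mathfrak{gl}_n$ containing $E_1$. Such an ideal contains all $ue_1^\top$ and $e_1u^\top$, so it is $\mathfrak{gl}_n$. ∎

Define $M^{[j]}$ by $\Lambda^je^{tM}=e^{tM^{[j]}}$. The map $M\mapsto M^{[j]}$ is an irreducible representation of $\mathfrak{gl}_n$. The operator $P_a=E_a^{[j]}$ is the coordinate projection onto the basis wedges that contain $e_a$, and

$$\Lambda^je^{sE_a}=I-P_a+e^sP_a. \tag{6}$$

A cone $\mathcal K$ is *proper* if it is closed and convex, has nonempty interior, and contains no line. Write $M\le M'$ if $(M'-M)\mathcal K\subset\mathcal K$. We use three facts from Perron–Frobenius theory [13, Chapter 1].

- **(F1)** If $M\ge0$, then $\rho(M)$ is an eigenvalue of $M$.
- **(F2)** If $0\le M\le M'$, then $\rho(M)\le\rho(M')$.
- **(F3)** If $M$ maps $\mathcal K\setminus\{0\}$ into $\operatorname{int}\mathcal K$, then $\rho(M)$ is a simple eigenvalue that exceeds the moduli of all others. It has a right eigenvector in $\operatorname{int}\mathcal K$ and a left eigenvector in the dual cone $\mathcal K^*$.

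**Proposition 5.2.** For $1\le j<n$, the following are equivalent:

1. The index $j$ is positive.
2. The operators $\Lambda^jg$, $g\in S$, preserve a common proper cone $\mathcal K$.
3. Condition $(D_j)$ holds.

*Proof. Step 1: if $\Delta_\Pi\ge0$ on $S$ for some $\Pi$ of rank $j$, then statement 2 holds.*

Write $\Lambda^j\Pi=v\xi$, and let $\mathcal K$ be the closed convex cone generated by the vectors $(\Lambda^jg)v$, $g\in S$. It is invariant. The subspaces $\mathcal K-\mathcal K$ and $\mathcal K\cap(-\mathcal K)$ are invariant under $S$, hence under $\mathfrak{gl}_n$ by Lemma 5.1. The first contains $v$, and the second lies in $\ker\xi$. By irreducibility, $\mathcal K$ is proper.

*Step 2: statement 2 implies $\operatorname{Re}\lambda_j>\operatorname{Re}\lambda_{j+1}$ and $\Delta_{\Pi_j}>0$ on $S$.*

The cone is also invariant under $\bar S$. Letting $s\to\pm\infty$ in (6) gives $0\le P_a\le I$. Put $H=A^{[j]}$ and $P_a(t)=E_a(t)^{[j]}$. For $0<t_1<\dots<t_N<1$,

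$$0\le e^HP_{a_N}(t_N)\cdots P_{a_1}(t_1)=e^{(1-t_N)H}P_{a_N}\cdots e^{(t_2-t_1)H}P_{a_1}e^{t_1H}\le e^H.$$

Suppose $\eta e^Hw=0$ for some nonzero $w\in\mathcal K$ and nonzero $\eta\in\mathcal K^*$. Then $\eta e^H$ annihilates all the vectors $P_{a_N}(t_N)\cdots P_{a_1}(t_1)w$, $N\ge0$. By analyticity this holds for arbitrary real times. By Lemma 5.1 these vectors span $\Lambda^j\mathbb R^n$, a contradiction.

So (F3) applies to $e^H$. Its dominant eigenvalue is simple and strictly dominant, which gives the gap. The corresponding spectral projection is $\Lambda^j\Pi_j=v\xi$, with $v\in\operatorname{int}\mathcal K$ and $\xi\in\mathcal K^*\setminus\{0\}$. For $g\in S$, the invertible map $\Lambda^jg$ sends $\operatorname{int}\mathcal K$ into itself. Hence $\Delta_{\Pi_j}(g)=\xi(\Lambda^jg)v>0$.

*Step 3: given the gap, the inequalities in $(D_j)$ are equivalent to $\Delta_{\Pi_j}\ge0$ on $S$.*

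Consider the products

$$g=\big(I+s_NE_{a_N}(t_N)\big)\cdots\big(I+s_1E_{a_1}(t_1)\big),\qquad t_1<\dots<t_N,\quad s_l>-1.$$

Each satisfies $e^{t_NA}ge^{-t_1A}\in\bar S$. Conversely, each product (5) is a limit of matrices $e^{TA}g$: split every $e^{V_l}$ into $r$ factors separated by short time intervals. Multiplying by $e^{tA}$ on either side changes $\Delta_{\Pi_j}$ by a positive factor. So $\Delta_{\Pi_j}\ge0$ on $S$ if and only if it is nonnegative on all these $g$.

Put $d_l=1+s_l$ and $\Gamma_{lm}=\Gamma_j(t_l-t_m)_{a_la_m}$. Lemma 4.1 and multilinearity in the rows give

$$\Delta_{\Pi_j}(g)=\sum_{\varepsilon\in\{0,1\}^N}(-1)^{\sum_l\varepsilon_l}\det(\Gamma-\operatorname{diag}\varepsilon)\prod_ld_l^{\,1-\varepsilon_l}.$$

A polynomial that is affine in each variable is nonnegative on the positive orthant exactly when all its coefficients are nonnegative. Indeed, each coefficient is isolated by sending every variable to $0$ or to $\infty$. This proves Step 3.

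Steps 1 and 2 give the equivalence of statements 1 and 2. Together with Step 3, they give the equivalence of statements 2 and 3. ∎

**Proposition 5.3.** If $j>n-r$, then $\beta_j=-\infty$. If $j\le n-r$ is positive, then $\beta_j=\operatorname{Re}(\zeta_1+\dots+\zeta_j)$.

*Proof.* Put $E=E_1+\dots+E_r$ and $F=I-E$. As $k\to\pm\infty$, exactly $r$ eigenvalues of $A+kE$ are $k+O(1)$, by Gershgorin's theorem. The others converge to the eigenvalues of $Z$, because

$$(-k)^{-r}\det(sI-A-kE)\to\det(sI-Z).$$

Constant gains with $k\to-\infty$ give the first assertion and the upper bound in the second.

For the lower bound, use the cone from Proposition 5.2. By (6), $\Lambda^je^V\ge\prod_a(I-P_a)=\Lambda^jF\ge0$ for every $V\in\mathcal V$. For $t>0$, the Lie product formula gives

$$\Lambda^je^{t(A+V)}\ \ge\ \lim_{N\to\infty}\Lambda^j\big(e^{tA/N}F\big)^N=\Lambda^j(0\oplus e^{tZ})\ \ge\ 0.$$

Multiplying these inequalities and approximating by piecewise constant gains, we obtain $\Lambda^jg\ge\Lambda^j(0\oplus e^{TZ})\ge0$ for all $g\in S_T$, $T>0$. By (F2), $L_j(g)\ge T\operatorname{Re}(\zeta_1+\dots+\zeta_j)$. ∎

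Propositions 3.1, 5.2 and 5.3 prove Theorem 4(c). This completes the proofs of Theorems 4 and 1.

## 6. Exceptional systems

### Proof of Theorem 2

By Proposition 5.2, condition $(D_j)$ depends only on $S$. It is therefore unchanged when $A$ is replaced by $A+kE_1$, and we may take $a=0$. Put

$$X=\begin{pmatrix}0&p\\0&0\end{pmatrix},\qquad Y=\begin{pmatrix}0&0\\q&0\end{pmatrix},\qquad R_t=\begin{pmatrix}1&0\\0&e^{tZ}\end{pmatrix}.$$

Suppose $(D_j)$ holds, and use the corresponding cone. With $P=E_1^{[j]}$, $P'=I-P$ and $H=A^{[j]}$, we have

$$X^{[j]}=PHP'=\lim_{t\downarrow0}t^{-1}Pe^{tH}P'\ge0,$$

and similarly $Y^{[j]}=P'HP\ge0$. Since $(0\oplus Z)^{[j]}=PHP+P'HP'$, we also have

$$\Lambda^jR_t=\lim_{N\to\infty}\big(Pe^{tH/N}P+P'e^{tH/N}P'\big)^N\ge0\qquad(t\ge0).$$

**(i)** If $(D_1)$ holds, then $h(t)E_1=XR_tY\ge0$ for $t\ge0$. Since $E_1\ge0$ is nonzero and the cone is proper, $h(t)\ge0$.

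Conversely, suppose $h\ge0$ on $[0,\infty)$. The entry $y(t)=\Phi(t)_{11}$ satisfies

$$\dot y=k(t)y+\int_0^th(t-s)y(s)\,ds,\qquad y(0)=1.$$

Up to its first zero we would have $y(t)\ge\exp\int_0^tk$. So $y$ never vanishes, and the index $1$ is positive.

The matrices $g^{-\top}$, $g\in S$, are the transition matrices of the pair $(-A^\top,\mathcal V)$. For that pair, $h(t)$ is replaced by $h(-t)$. Jacobi's identity for complementary minors reads

$$\Delta_{I-\Pi^\top}(g^{-\top})=\Delta_\Pi(g)/\det g.$$

So $n-1$ is positive for $(A,\mathcal V)$ exactly when $1$ is positive for $(-A^\top,\mathcal V)$.

**(ii)** The eigenvalues of $X+Y$ are $\pm\sqrt{h(0)}$ and $n-2$ zeros. If $h(0)<0$, then $(X+Y)^{[j]}\ge0$ has positive spectral radius but no nonzero real eigenvalue. This contradicts (F1).

For every real $k$, the matrix $A+kE_1$ has a spectral gap at $j$. Its $j$ rightmost eigenvalues therefore form a multiset closed under conjugation. Let $k\to-\infty$ and $k\to+\infty$ along subsequences. In the second case one real eigenvalue escapes to $+\infty$. We obtain conjugation-closed multisets of $j$ and of $j-1$ rightmost zeros.

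Both multisets contain all zeros strictly to the right of the line $\operatorname{Re}s=\operatorname{Re}\zeta_j$, and their other members lie on this line. One of them has an odd number of members on the line. Hence the line contains a real zero.

**(iii)** Here $\{R_t:t\in\mathbb R\}$ is bounded, so the closure of $\{R_t:t\ge0\}$ is a compact group. If some $(D_j)$ holds, then $\Lambda^jR_t\ge0$ for every real $t$, and so $(X+R_tYR_{-t})^{[j]}\ge0$. The eigenvalues of $X+R_tYR_{-t}$ are $\pm\sqrt{h(t)}$ and $n-2$ zeros. As in (ii), $h(t)\ge0$. Now apply (i) and Theorem 1(c). ∎

### Proof of Theorem 3

Let $h(t)=\alpha_0+\sum_l\alpha_l\cos\omega_lt$, with nonzero coefficients and distinct $\omega_l>0$. It is realized by the exceptional system with $a=0$ and

$$Z=0\oplus\bigoplus_l\begin{pmatrix}0&-\omega_l\\ \omega_l&0\end{pmatrix},\qquad q=(1,1,0,1,0,\dots)^\top,\qquad p=(\alpha_0,\alpha_1,0,\alpha_2,0,\dots).$$

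This system is minimal because $(Z,q,p)$ is. By Theorem 2(iii), it is stabilizable if and only if $h$ takes a negative value.

First take $h(t)=\alpha+\cos t+\cos\omega t$, with $0<\alpha<2$ and $\omega>1$. The system has order six, and its entries are affine in $(\alpha,\omega)$. Consider the set of $\omega>1$ for which some $\alpha\in(0,2)$ gives a system that is not stabilizable. By Kronecker's theorem it contains no irrational number. It contains every positive even integer, since then the periodic function $\cos t+\cos\omega t$ has minimum greater than $-2$.

This set is infinite and has empty interior, so it is not semialgebraic. The first assertion follows from the Tarski–Seidenberg theorem.

For the second assertion we reduce from MAX-CUT. Take a graph on the vertices $1,\dots,m$ with $\nu\ge1$ edges and maximum cut size $\mu$, and an integer $\kappa$. Put $\omega=16\nu$ and

$$h(t)=2\kappa-\nu-\tfrac12+\sum_{\text{edges }\{i,l\}}\cos(\omega^it)\cos(\omega^lt).$$

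Expanding the products gives a rational realization of polynomial bit size. The minimum of $\sum_{\text{edges}}x_ix_l$ on $[-1,1]^m$ is attained at a vertex of the cube and equals $\nu-2\mu$. So $h\ge3/2$ if $\mu<\kappa$.

If $\mu\ge\kappa$, encode a maximum cut by $\varepsilon\in\{0,1\}^m$ and set $t=\pi\sum_l\varepsilon_l\omega^{-l}$. Modulo $2\pi$, each $\omega^it$ is within $\pi/(\omega-1)$ of $\pi\varepsilon_i$. Hence

$$h(t)\le-\tfrac12+\frac{2\pi\nu}{16\nu-1}<0.$$

Thus the system is stabilizable exactly when $\mu\ge\kappa$. ∎

## 7. Proof of Theorem 5

Assume first that $(A,B,C)$ is minimal. With $x(t)=e^{tA}w(t)$, equation (3) becomes

$$\dot w(t)=H_K(t)\,w(t-\tau),\qquad H_K(t)=e^{-tA}BK(t)Ce^{(t-\tau)A}.$$

Let $\mathcal W$ be the span of the matrices $e^{-tA}BKCe^{(t-\tau)A}$, over all real $t$ and constant $K$. For every nonempty open interval $J$,

$$\Big\{\int_JH_K(t)\,dt:K\in C_c^\infty(J)\Big\}=\mathcal W. \tag{7}$$

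Indeed, a linear functional that vanishes on the left side vanishes on the spanning matrices with $t\in J$. By analyticity it vanishes on all of them.

**The products $W'W$ with $W,W'\in\mathcal W$ span $\mathbb R^{n\times n}$.** These products include

$$e^{-t'A}BK'\,\big[Ce^{(t'-t-\tau)A}B\big]\,KCe^{(t-\tau)A}.$$

By minimality and analyticity, the bracket is nonzero for a dense set of pairs $(t,t')$. For such a pair, the matrices $K'[\,\cdot\,]K$ span all gain matrices. By continuity, the span of the products contains $e^{-t'A}BK''Ce^{(t-\tau)A}$ for all $t,t',K''$. These matrices span $\mathbb R^{n\times n}$ by controllability and observability.

**Construction of the gain.** Write

$$e^{-TA}M-I=\sum_{i=1}^{n^2}W_i'W_i,\qquad W_i,W_i'\in\mathcal W.$$

Fix $0<\delta<\min(\tau,T-2\tau)$. In $(\tau,\tau+\delta)$ choose disjoint open intervals, ordered from left to right as

$$J_{1,1},\ J_{1,2},\ J_{1,3},\ J_{1,4},\ J_{2,1},\ \dots,\ J_{n^2,4}.$$

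By (7) there is a smooth gain on $[0,T]$ that vanishes outside the intervals in the table and has the listed integrals.

| Interval | $J_{i,1}$ | $J_{i,3}$ | $J_{i,2}+\tau$ | $J_{i,4}+\tau$ |
|---|---|---|---|---|
| $\int H_K$ | $W_i$ | $-W_i$ | $W_i'$ | $-W_i'$ |

On $[0,\tau]$ the gain is zero, so $w=w_0:=x(0)$ there, whatever the initial history. It follows that $w=(I+W_i)w_0$ on $J_{i,2}$, while $w=w_0$ on $J_{i,4}$ and at time $2\tau$. Therefore

$$w(T)=w_0+\sum_i\big(W_i'(I+W_i)-W_i'\big)w_0=e^{-TA}Mw_0.$$

Extend $K$ periodically. Then $x((l+1)T)=Mx(lT)$, and on $[lT,(l+1)T]$ the solution is bounded by a fixed multiple of $\|x(lT)\|$. For $M=0$ this gives Lyapunov stability and $x(t)=0$ for $t\ge T$.

**General triples.** Use the gain with $M=0$ for the minimal part. In Kalman form, the map $x(0)\mapsto x(T)$ is block triangular. Its eigenvalues are zero or of the form $e^{T\lambda}$, with $\lambda$ an uncontrollable or unobservable eigenvalue. So stabilizability and detectability are sufficient. They are necessary because the uncontrollable quotient evolves independently of $K$, and unobservable free motions solve (3) for every $K$.

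**Sharpness.** Take the minimal system $A=\operatorname{diag}(0,1)$, $B=(1,1)^\top$, $C=(1,-1)$. Suppose some gain makes every solution vanish at time $2\tau$. By approximation, this also holds for the history that is zero on $[-\tau,0)$ with $x(0)$ arbitrary. Then $\int_\tau^{2\tau}H_K=-I$. But the diagonal of this integral is a multiple of $(1,-e^{-\tau})$, a contradiction. So this system has no settling time $T\le2\tau$. ∎

## References

1. R. W. Brockett, A stabilization problem, in *Open Problems in Mathematical Systems and Control Theory*, Springer, 1999, 75–78.
2. T. Insperger and G. Stépán, Brockett problem for systems with feedback delay, *IFAC Proceedings Volumes* 41(2) (2008), 11491–11496.
3. G. A. Leonov, Brockett's problem in the theory of stability of linear differential equations, *St. Petersburg Math. J.* 13 (2002), 613–628.
4. L. Moreau and D. Aeyels, Periodic output feedback stabilization of single-input single-output continuous-time systems with odd relative degree, *Systems & Control Letters* 51 (2004), 395–406.
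5. J. C. Allwright, A. Astolfi and H. P. Wong, A note on asymptotic stabilization of linear systems by periodic, piecewise constant, output feedback, *Automatica* 41 (2005), 339–344.
6. I. V. Boikov, The Brockett stabilization problem, *Automation and Remote Control* 66 (2005), 746–751.
7. Z. Sun, A time-varying matrix solution to the Brockett decentralized stabilization problem, arXiv:2303.15924 (2023).
8. S. M. Meerkov, Principle of vibrational control: theory and applications, *IEEE Trans. Automatic Control* 25 (1980), 755–762.
9. K.-K. Zhang and E. Fridman, Using delays for prescribed-time static output feedback stabilization of LTI controllable and observable systems, arXiv:2610.38417 (2026).
10. J. Bochi and I. D. Morris, Continuity properties of the lower spectral radius, *Proc. London Math. Soc.* 110 (2015), 477–509.
11. E. V. Castelani, J. A. N. Cossich, A. J. Santana and E. C. Viscovini, Invariant cones for semigroups and controllability of bilinear control systems, arXiv:2107.11475 (2021).
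12. P. C. Bell, J.-C. Delvenne, R. M. Jungers and V. D. Blondel, The continuous Skolem–Pisot problem, *Theoretical Computer Science* 411 (2010), 3625–3634.
13. A. Berman and R. J. Plemmons, *Nonnegative Matrices in the Mathematical Sciences*, SIAM, 1994.
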